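\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{Def}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ve}{\varepsilon}
\newcommand{\J}{\mathcal J}
\newcommand{\Y}{\mathbf Y}
\newcommand{\y}{\mathbf y}
\newcommand{\Q}{\mathcal Q}
\newcommand{\B}{\mathcal B}
\newcommand{\Rg}{\mathcal R}
\newcommand{\E}{\mathcal E}
\newcommand{\nn}[1]{[\![#1]\!]}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\title[Long time well-posedness of the inviscid primitive equations]{Long time well-posedness and quasi-geostrophic limit of the inviscid primitive equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the inviscid Boussinesq equations for a stably stratified, possibly rotating, fluid between two rigid lids, with an arbitrary smooth buoyancy frequency. The equations depend on an amplitude parameter $\ve$ and a shallowness parameter $\mu$. For Sobolev data satisfying two conditions on the lids, both preserved by the flow, we prove well-posedness on a time scale $O(\frac1\ve)$, uniformly in $\mu$. This includes $\mu=0$, which gives the inviscid primitive equations. For unbalanced data, the time scale known before was $O(\frac{\sqrt\mu}{\ve})$, with a constant buoyancy frequency.

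In the rotating case we then justify the quasi-geostrophic approximation, with an error $O(\ve)$ and no relation between $\ve$ and $\mu$. For balanced data it holds up to time $T/\ve$ for every $T$. The proof uses a nonlocal symmetrizer built on a half-integration along particle trajectories.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Stratified flow models}
Large-scale motions of the ocean take place in a thin, rotating and stably stratified layer. Without dissipation, they are described by the dimensionless Boussinesq system
\begin{equation}\label{PE}
\begin{cases}
Du+fu^\perp+\nabla p=0,\\
\mu Dw+\partial_zp=b,\\
Db+N^2(z)w=0,\\
\nabla\cdot u+\partial_zw=0,\qquad w|_{z=0,1}=0,
\end{cases}
\qquad D=\partial_t+\ve(u\cdot\nabla+w\partial_z),
\end{equation}
for $(x,z)\in\Omega=\mathbb T^2\times(0,1)$. Here $u\in\mathbb R^2$ and $w$ are the horizontal and vertical velocities, $p$ is the periodic pressure, and $b$ is the buoyancy perturbation. The buoyancy frequency $N\in C^\infty([0,1])$ is positive, and $f\in\mathbb R$ is the Coriolis parameter. The number $\ve$ measures the amplitude of the motion, and is the Rossby number when $f=1$. The number $\mu$ is the square of the ratio of the depth to the horizontal scale.

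In the ocean $\mu$ can be as small as $10^{-6}$, and circulation models usually set $\mu=0$. System \eqref{PE} is then known as the \emph{inviscid primitive equations}. In this case $w$ has no evolution equation of its own, and it is one derivative less regular than $u$.

For $f\neq0$ and small $\ve$, Charney \cite{Ch} derived a much simpler model for the evolution in the slow time $\tau=\ve t$. This is the quasi-geostrophic system
\begin{equation}\label{QG}
\partial_\tau\bar q+\nabla^\perp\psi\cdot\nabla\bar q=0,\qquad
\bar q=\Delta\psi+f^2\partial_z(N^{-2}\partial_z\psi),\qquad \partial_z\psi|_{z=0,1}=0,
\end{equation}
with $(u,w,b)\approx(\nabla^\perp\psi,0,f\partial_z\psi)$.

\subsection{Full justification}
To justify \eqref{QG} in the regime where it is used, three things have to be shown.
\begin{enumerate}
\item Solutions of \eqref{QG} exist for $\tau=O(1)$.
\item Solutions of \eqref{PE} exist and stay bounded for $t=O(\frac1\ve)$, uniformly in $\mu$.
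\item The two solutions stay close on this interval, uniformly in $\mu$.
\end{enumerate}
Bourgeois and Beale \cite{BB} settled the first point, globally in time. The second is the main obstacle. It is also of interest for $f=0$, since $\frac1\ve$ is the time scale on which internal waves interact \cite{DLS}. \emph{The purpose of this paper is to prove the second and third points, for a general stratification and down to $\mu=0$.}

\subsection{Former well-posedness results}
For fixed $\mu>0$, the limit $\ve\to0$ has been studied extensively. It was justified in \cite{BB} for data close to geostrophic balance and satisfying compatibility conditions on the lids. For constant $N$, unbalanced data were treated by Embid and Majda \cite{EM} in a periodic box, and by Bardos, Liu and Titi \cite{BLT} in a channel. These results are not uniform as $\mu\to0$.

The dependence on $\mu$ was examined, for $f=0$, by Desjardins, Lannes and Saut \cite{DLS}. They reached the time $O(\sqrt\mu/\ve)$ when $N$ is constant and the data satisfy a hierarchy of compatibility conditions on the lids. Fradin \cite{Fr} allowed a variable $N$, a small shear flow and non-Boussinesq effects. His time of existence is at most of order $(1+\ve/\sqrt\mu)^{-1}$. He points out that it does not grow as $\ve\to0$, and compares the difficulty with that of water waves over a large bathymetry. For recent progress on the latter problem, see \cite{FM}.

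For $\mu=0$, local well-posedness is known for analytic data \cite{KTVZ}. The effect of fast rotation on homogeneous analytic solutions is studied in \cite{GILT}. In Sobolev spaces the system is ill-posed in general \cite{Re,HN}, and this persists for some stably stratified flows \cite{BCE}. Positive results in finite regularity assume a convex velocity profile in a homogeneous fluid \cite{MW}, or add a diffusivity \cite{BD} or a viscosity \cite{CT,LWD}. None of these works gives the second point above.

\subsection{Main results}
We fix $N$, $f$, and a number $\mu_0\in(0,1]$ such that
\begin{equation}\label{fN}
\mu_0f^2<\min N^2 .
\end{equation}
In physical units, this says that the Coriolis frequency is below the buoyancy frequency. If $f=0$ one may take $\mu_0=1$. By a \emph{solution} on $[0,t_1]$ we mean one with $(u,b)\in C^5([0,t_1]\times\overline\Omega)$.

\begin{Def}[Admissible data]
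We call $(u_0,b_0)\in H^{15}(\Omega)$ admissible if $\int_0^1\nabla\cdot u_0\,dz=0$ and
\begin{equation}\label{lids}
b_0=0,\qquad \partial_zu_0=0\qquad\text{on } z=0,1.
\end{equation}
We then set $w_0=-\int_0^z\nabla\cdot u_0$. The data have size $M$ if $\|(u_0,b_0)\|_{H^{15}}\le M$.
\end{Def}

\begin{thm}\label{T1}
For every $M>0$ there are $T,\ve_0,C>0$ with the following property. Let $0<\ve\le\ve_0$ and $0\le\mu\le\mu_0$. For all admissible data of size $M$, system \eqref{PE} has a unique solution on $[0,T/\ve]$, and
\begin{equation}\label{bound}
\sup_{t\in[0,T/\ve]}\big(\|(u,w,b)\|_{H^2}+\|(u,w,b)\|_{W^{1,\infty}}\big)\le C .
\end{equation}
Two such solutions satisfy
\begin{equation}\label{lip}
\sup_{t\in[0,T/\ve]}\|(u,w,b)-(u',w',b')\|_{L^2}\le C\|(u_0,b_0)-(u_0',b_0')\|_{H^{15}} .
\end{equation}
\end{thm}

\begin{remark}
The proof also gives uniform bounds on higher derivatives along the surfaces of constant density; see \eqref{apriori}. We have not tried to optimize the number of derivatives.
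\end{remark}

\begin{remark}\label{necessary}
The first condition in \eqref{lids} says that the density is constant on each lid, as in \cite{BB,Fr}. The second is needed for \eqref{bound} already in the linear problem. Indeed, let $N=1$, $f=\mu=\ve=0$, $b_0=0$ and $u_0=((z^2-\frac13)\cos x_1,0)$. Then
\[
b=-\sin x_1\sum_{j\ge1}\frac{4(-1)^j}{(j\pi)^2}\sin\Big(\frac t{j\pi}\Big)\sin(j\pi z),
\]
so $\|\partial_z^2b\|_{L^2}$ grows like $\sqrt t$.
\end{remark}

Now let $f\ne0$. To admissible data we associate the global solution $(\bar q,\psi)$ of \eqref{QG} with
\[
\bar q(0)=\curl u_0+f\partial_z(N^{-2}b_0).
\]
The next result allows inertia-gravity waves of order one.

\begin{thm}\label{T2}
Let $f\ne0$. In the setting of Theorem \ref{T1}, for $0\le t\le T/\ve$,
\begin{gather*}
\big\|\big(\curl u+f\partial_z(N^{-2}b)\big)(t)-\bar q(\ve t)\big\|_{L^2}\le C\ve,\\
\Big\|\ve\int_0^t\Big((u,b)(t')-(\nabla^\perp\psi,f\partial_z\psi)(\ve t')\Big)dt'\Big\|_{L^2}\le C\ve,
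\end{gather*}
with $C$ independent of $\ve$ and $\mu$.
\end{thm}

If the waves are initially small, no averaging is needed and $T$ is arbitrary. We measure the imbalance of the data by
\[
\delta=\|(u_0,b_0)-(\nabla^\perp\psi,f\partial_z\psi)(0)\|_{H^4}.
\]

\begin{thm}\label{T3}
Let $f\ne0$. For all $M,T>0$ there are $\ve_1,C>0$ with the following property. Let $0\le\mu\le\mu_0$, and take admissible data of size $M$ with $\ve+\delta\le\ve_1$. Then the solution of \eqref{PE} exists on $[0,T/\ve]$, satisfies \eqref{bound}, and
\[
\sup_{t\in[0,T/\ve]}\|(u,w,b)(t)-(\nabla^\perp\psi,0,f\partial_z\psi)(\ve t)\|_{L^2}\le C(\ve+\delta).
\]
\end{thm}

\begin{remark}
For balanced data $f\partial_zu_0=\nabla^\perp b_0$, so the second condition in \eqref{lids} follows from the first.
\end{remark}

\subsection{Strategy and outline}
Our approach resembles that of Paulsen \cite{Pa} to Whitham--Boussinesq systems, which builds on Wang \cite{Wa}. A nonlocal operator of half-integer order is placed in the energy so that the terms losing derivatives cancel. As in \cite{Pa}, the commutators are then estimated with their exact dependence on the parameters, and this decouples $\ve$ from $\mu$.

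The analogy is visible in isopycnal coordinates, used for stratified flows in \cite{BD,Fr}. For $\mu=0$, system \eqref{PE} becomes a family of shallow water systems whose pressure is a smoothed version of the layer thickness, as in the second system of \cite{Pa}. The term that loses a derivative is the shear term $\ve w\partial_zu$. Bounding it by $\sqrt\mu w$ is what leads to the time $\sqrt\mu/\ve$.

To cancel this term, we use the operator
\[
\J=(1+D)^{-\frac12}.
\]
The exponent comes from Howard's proof \cite{Ho} of Miles' theorem \cite{Mi}, where a normal mode of a shear flow is divided by the square root of its Doppler-shifted speed. Commuting $\J$ with the vertical derivative produces half of the shear term. This happens twice, and the cancellation is exact. Because of the shift by $1$, the memory of $\J$ has length $O(1)$. All other commutators are therefore $O(\ve)$ on the whole interval $[0,T/\ve]$.

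A second difficulty is that $\partial_z$ commutes neither with $N(z)$ nor with the boundary conditions, and the resulting errors carry no factor $\ve$. We therefore use only two vertical derivatives. We control them by quadratic forms that the linear flow conserves exactly, for every $N$. Two derivatives are enough because there is no vertical advection in isopycnal coordinates. As in \cite{BK,BM}, time derivatives are included in the norms.

Section \ref{S2} contains the reformulation and the commutator estimates, with two proofs deferred to the appendix. The energy estimates are in Sections \ref{S3} and \ref{S4}. Theorem \ref{T1} is proved in Section \ref{S5}, and Theorems \ref{T2} and \ref{T3} in Section \ref{S6}.

\subsection{Notation}
\begin{itemize}
\item $\nabla$ and $\Delta$ act in $x$. We set $a^\perp=(-a_2,a_1)$, $\curl=\nabla^\perp\cdot$ and $e_3=(0,0,1)$. A vector of $\mathbb R^3$ is written $A=(A_h,A_3)$.
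\item The isopycnal variable is $r$, and $\nabla_\mu=(\sqrt\mu\nabla,\partial_r)$, $\Delta_\mu=\nabla_\mu\cdot\nabla_\mu$.
\item $\partial^\alpha$ is a \emph{tangential} derivative, that is, a derivative in $(t,x_1,x_2)$ at fixed $r$.
\item $\|\cdot\|$ is the norm of $L^2(\Omega)$, and $\int$ without limits is the integral over $\Omega$. At a given time,
\[
\|g\|_j=\sum_{|\alpha|\le j}\|\partial^\alpha g\|,\qquad |g|_j=\sum_{|\alpha|\le j}\|\partial^\alpha g\|_{L^\infty}.
\]
\item $C_0$ depends only on $N,f,\mu_0$. In Sections \ref{S2}--\ref{S4}, $C$ may also depend on the numbers $K,T$ in \eqref{H}, and $\ve$ is small in terms of $K,T$. No constant depends on $\ve$ or $\mu$.
\end{itemize}

\section{Preliminary results}\label{S2}

\subsection{Isopycnal coordinates}
Consider a solution with admissible data, and put $U=(u,w)$. The horizontal vorticity $\Theta=\partial_zu-\mu\nabla w$ satisfies
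\begin{equation}\label{vort}
D\Theta_i+f(\partial_zu^\perp)_i+\partial_ib=\ve\big(\mu\,\partial_iU\cdot\nabla_{x,z}w-\partial_zU\cdot\nabla_{x,z}u_i\big),\qquad i=1,2.
\end{equation}
On the lids $Db=0$, so $b=0$ there for all times. On the lids, \eqref{vort} is then a linear homogeneous equation for $\Theta=\partial_zu$. Hence both conditions in \eqref{lids} are preserved.

Let $B(z)=\int_0^zN^2$. The total buoyancy $B+\ve b$ is transported. As long as $\partial_z(B+\ve b)>0$, we define $r\in[0,1]$ and $\eta$ by
\[
B(r)=B(z)+\ve b,\qquad z=r+\ve\eta(t,x,r).
\]
Then
\begin{equation}\label{beta}
b=-\eta\int_0^1N^2(r+s\ve\eta)\,ds .
\end{equation}
From now on the unknowns are functions of $(t,x,r)$, $\nabla$ is taken at fixed $r$, and $N=N(r)$. Set
\[
h=1+\ve\eta_r,\qquad \sigma=\ve u_r .
\]
Derivatives at fixed $z$ are marked by a superscript $z$. The chain rule gives
\[
D=\partial_t+\ve u\cdot\nabla,\qquad \nabla^z=\nabla-\ve h^{-1}(\nabla\eta)\partial_r,\qquad \partial_z=h^{-1}\partial_r,\qquad \nabla^zb=-N^2h^{-1}\nabla\eta .
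\]
With $\Pi=p-\ve^{-1}\int_r^z(B(r)-B(z'))\,dz'$, system \eqref{PE} becomes
\begin{equation}\label{iso}
\begin{cases}
Du+fu^\perp+\ve\mu(Dw)\nabla\eta+\nabla\Pi=0,\\
\mu hDw+N^2\eta+\Pi_r=0,\\
D\eta=w,\qquad D\eta_r+h\nabla\cdot u=0 .
\end{cases}
\end{equation}

We need two more unknowns. Put $N_\mu^2=N^2-\mu f^2$, which is bounded below by \eqref{fN}, and
\[
\theta=N_\mu^{-2}(\Theta+\mu f\nabla^\perp\eta),\qquad
q=h^{-1}\big(\curl^zu-f\eta_r-\ve\,\Theta^\perp\cdot\nabla\eta\big).
\]
Note that $\eta$, $w$ and $\theta$ vanish at $r=0,1$. We collect the quantities to be estimated in
\[
\Y=(u,\ \eta,\ w,\ \nabla_{x,r}u,\ \nabla_{x,r}\eta,\ \nabla_\mu w,\ \theta,\ q).
\]
This vector contains $\sqrt\mu\nabla w$ but not $\nabla w$.

The letter $\Q$ stands for any polynomial in $\Y$ and $h^{-1}$ in which every monomial has a factor from $\Y$. Its coefficients are smooth functions of $r$, bounded with their derivatives uniformly in $\ve$ and $\mu$. Finally, let
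\[
P=\begin{pmatrix}hI_2&-\ve\sqrt\mu\nabla\eta\\-\ve\sqrt\mu\nabla\eta^T&h^{-1}(1+\ve^2\mu|\nabla\eta|^2)\end{pmatrix}.
\]
This matrix is symmetric, and
\begin{equation}\label{P}
P=I_3+\ve\Q,\qquad Pe_3=h^{-1}e_3+\ve\sqrt\mu\,\Q .
\end{equation}

\begin{lemma}\label{identities}
We have
\begin{gather}
\nabla\cdot u+w_r=\ve\Q,\quad N_\mu^2\theta=u_r-\mu\nabla w+\mu f\nabla^\perp\eta+\ve\Q,\quad q=\curl u-f\eta_r+\ve\Q,\label{N1}\\
D\nabla_{x,r}\eta=\nabla_{x,r}w+\ve\Q,\qquad D\theta+f\theta^\perp-\nabla\eta=\ve\Q,\qquad Dq=0,\label{N2}\\
\nabla_\mu\cdot\Big(PD\nabla_\mu w+\big(f^2\eta_r+fq-h^{-1}\sigma\cdot\nabla w\big)e_3+\ve\Q\Big)+N^2\Delta\eta=0.\label{N3}
\end{gather}
Moreover, $m=\int hu$ satisfies $m'=-fm^\perp$.
\end{lemma}

\begin{proof}
The relations \eqref{N1} follow from incompressibility and the definitions. The first equation in \eqref{N2} is the gradient of $D\eta=w$. By \eqref{vort}, $D\Theta+fu_r^\perp-N^2\nabla\eta=\ve\Q$. Therefore
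\[
N_\mu^2D\theta=-f\Theta^\perp+N^2\nabla\eta+\ve\Q=-fN_\mu^2\theta^\perp+N_\mu^2\nabla\eta+\ve\Q .
\]

The equation $Dq=0$ is Ertel's theorem. Indeed, $a=fe_3+\ve(\Theta^\perp,\curl^zu)$ satisfies
\[
Da=\ve\,a\cdot\nabla_{x,z}U-\ve\big((\nabla^zb)^\perp,0\big).
\]
The last term is orthogonal to $\nabla_{x,z}r=h^{-1}(-\ve\nabla\eta,1)$, and $Dr=0$. Hence $a\cdot\nabla_{x,z}r=f+\ve q$ is transported.

For \eqref{N3}, we eliminate $p$ from \eqref{PE}. Since $\nabla^z\cdot Du+\partial_zDw=\ve\tr((\nabla_{x,z}U)^2)$, this gives
\[
\nabla^z\cdot(\mu\nabla^zDw-\nabla^zb)+\partial_z\Big(\partial_zDw+f\curl^zu-\ve\tr((\nabla_{x,z}U)^2)\Big)=0 .
\]
Here $\ve\tr((\nabla_{x,z}U)^2)=2h^{-1}\sigma\cdot\nabla w+\ve\Q$. For any vector field $A$,
\[
h(\nabla^z\cdot A_h+\partial_zA_3)=\nabla\cdot(hA_h)+\partial_r(A_3-\ve\nabla\eta\cdot A_h).
\]
We obtain
\[
\nabla_\mu\cdot(P\nabla_\mu Dw)+N^2\Delta\eta+\partial_r\big(f^2\eta_r+fq-2h^{-1}\sigma\cdot\nabla w+\ve\Q\big)=0 .
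\]
Now $\nabla_\mu Dw=D\nabla_\mu w+(\sigma\cdot\nabla w)e_3+\ve\Q$, and \eqref{P} yields \eqref{N3}. The last claim follows by integrating the first equation of \eqref{PE}.
\end{proof}

\subsection{Commutator estimates}
Let $K\ge1$ and $T>0$. We assume that the solution is defined in isopycnal coordinates on $[0,t_1]$, and that
\begin{equation}\label{H}
t_1\le T/\ve,\qquad \sup_{[0,t_1]}|\Y|_3\le K,\qquad \ve K\le\tfrac12 .
\end{equation}
Let $X_t$ be the flow of $(\ve u,0)$ in $\Omega$. It preserves $r$ and, by \eqref{iso}, the measure $h\,dx\,dr$. Since $\frac12\le h\le2$, transport by the flow changes $L^2$ norms by a factor at most $2$.

Let $\Phi$ be the Jacobian matrix of $X_t$, viewed as a function along the trajectories. Then
\[
D\Phi=L\Phi,\qquad Dh=-h\tr L,\qquad\text{where}\quad LA=(\ve A_h\cdot\nabla u+A_3\sigma,\ 0).
\]
By \eqref{H} and Gr\"onwall's lemma,
\begin{equation}\label{coef}
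|c|\le C,\qquad |Dc|+|D^2c|+|D^3c|\le C\ve\qquad\text{for } c\in\{\Phi^{\pm1},h^{\pm1},P,\sigma\}.
\end{equation}
Also $|L|+|\sigma|\le C\ve$.

\begin{Def}
Let $k(t)=e^{-t}/\sqrt{\pi t}$, so that $\int_0^\infty k=1$. We define
\[
(\J g)(t,X_t(y))=\int_0^tk(t-t')\,g(t',X_{t'}(y))\,dt',\qquad
\nn g_t=\|g(0)\|+\sup_{t'\le t}\|\J g(t')\| .
\]
\end{Def}

The operator $\J$ commutes with functions of $r$ and preserves vanishing on the lids. It satisfies $\|\J g(t)\|\le2\sup_{[0,t]}\|g\|$. We write $g^\circ$ for the initial value of $g$ transported by the flow.

\begin{lemma}\label{comm}
Let $g$ be continuous.
\begin{itemize}
\item We have $(1+D)\J^2g=g$. If $g\in C^1$, then
\begin{equation}\label{JD}
D\J g=\J Dg+k(t)g^\circ,\qquad g=e^{-t}g^\circ+\J^2(g+Dg).
\end{equation}
\item Let $c$ be a scalar or matrix function, and $c_j=\sup|D^jc|$. Then
\begin{equation}\label{exp}
\J(cg)=c\J g+R_1=c\J g-\tfrac12(Dc)\J^3g+R_2,
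\end{equation}
where, at time $t$ and with suprema over $[0,t]$,
\begin{gather*}
\|R_1\|\le C_0c_1\sup\|\J g\|,\qquad \|DR_1\|\le C_0(c_1+c_2)\sup\|\J g\|,\\
\|R_2\|+\|DR_2\|\le C_0(c_2+c_3)\sup\|\J^3g\| .
\end{gather*}
In particular,
\begin{equation}\label{prod}
\nn{cg}_t\le C_0(c_0+c_1)\nn g_t .
\end{equation}
\end{itemize}
\end{lemma}

The proof is in Appendix \ref{A1}. From \eqref{JD} and \eqref{prod} we see that $\J$ can be removed at the cost of one tangential derivative:
\begin{equation}\label{remove}
\|g(t)\|\le C_0\sum_{|\alpha|\le1}\nn{\partial^\alpha g}_t .
\end{equation}
The next lemma shows how $\J$ acts on gradients and on divergence-free fields.

\begin{lemma}\label{geom}
For $g\in C^1$,
\begin{equation}\label{grad}
\nabla_{x,r}\J g=\Phi^{-T}\J(\Phi^T\nabla_{x,r}g),\qquad
\|\nabla_{x,r}\J g-\J\nabla_{x,r}g\|\le C\ve\nn{\nabla_{x,r}g}_t .
\end{equation}
If $A$ is continuous and $\nabla_{x,r}\cdot A=0$ in the sense of distributions, then the same holds for
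\[
\tilde A=h\Phi\,\J(h^{-1}\Phi^{-1}A).
\]
Finally, $\int h\,\J(h^{-1}g)=\int_0^tk(t-t')\big(\int g(t')\big)dt'$ for continuous $g$.
\end{lemma}

\begin{proof}
In the Lagrangian variable $y$, the operator $\J$ is a convolution in time and commutes with $\nabla_y=\Phi^T\nabla_{x,r}$. This gives the identity in \eqref{grad}, and the estimate follows from \eqref{exp} and \eqref{coef}.

Since $\det\Phi=h^\circ/h$, a change of variables shows that $A$ is divergence-free if and only if $h^\circ h^{-1}\Phi^{-1}A$ is divergence-free in $y$. Convolution in time preserves this property. The last claim is the invariance of $h\,dx\,dr$.
\end{proof}

\subsection{Classical estimates}
Apply $\sup_r|a|^2\le\|a\|_{L^2_r}^2+2\|a\|_{L^2_r}\|a_r\|_{L^2_r}$ to each Fourier coefficient of $g$, and use $H^{5/4}(\mathbb T^2)\subset L^\infty$. This gives
\begin{equation}\label{sob}
\|g\|_{L^\infty}^2\le C_0\|g\|_{L^2_rH^{5/2}_x}\big(\|g\|+\|g_r\|\big).
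\end{equation}

For $\mu>0$, a dilation in $x$ turns \eqref{PE} into the incompressible Euler equations, coupled to a transport equation by terms of order zero. The following statement is classical; see \cite{Te,Fe} for the method and \cite{BB,DLS} for stratified fluids.

\begin{prop}\label{local}
Let $\mu>0$. Divergence-free data in $H^{14}$ with $w_0|_{z=0,1}=0$ generate a unique maximal solution $(u,w,b)\in C([0,t^*);H^{14})$, which is $C^{12}$ in space and time. If $t^*<\infty$, then $\|(u,w,b)\|_{W^{1,\infty}}$ is unbounded on $[0,t^*)$.
\end{prop}

\begin{prop}[\cite{BB}]\label{QGglobal}
If $\bar q(0)\in H^{14}$ has mean zero, then \eqref{QG} has a unique global solution with $\bar q\in C([0,\infty);H^{14})$ and $\int\psi=0$. On $[0,T]$, the norms $\|\bar q\|_{H^{14}}$ and $\|\psi\|_{H^{16}}$ are bounded in terms of $T$ and $\|\bar q(0)\|_{H^{14}}$.
\end{prop}

Our norms contain time derivatives, so we have to bound these at $t=0$. This is done in Appendix \ref{A2}.

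\begin{lemma}\label{initial}
For admissible data of size $M$, the time derivatives of a solution at $t=0$ are determined by the data. There is $M_1$, depending only on $M,N,f,\mu_0$, such that for small $\ve$ and $0\le\mu\le\mu_0$,
\begin{gather}
\|\Y(0)\|_{10}+\|\partial_r\Y(0)\|_6\le M_1,\label{I1}\\
\|(\Y-\Y')(0)\|_1\le M_1\|(u_0,b_0)-(u_0',b_0')\|_{H^{15}},\label{I2}\\
\|\partial_t\Y(0)\|_1\le M_1(\ve+\delta)\qquad\text{if }f\ne0.\label{I3}
\end{gather}
\end{lemma}

\section{A priori estimates}\label{S3}

\subsection{Estimates for the linearized system}
Tangential derivatives of a solution, and differences of two solutions, satisfy the following linear version of Lemma \ref{identities}:
\begin{gather}
\nabla\cdot v+\omega_r=\ve F_1,\quad N_\mu^2\vartheta=v_r-\mu\nabla\omega+\mu f\nabla^\perp\zeta+\ve F_2,\quad \varrho=\curl v-f\zeta_r+\ve F_3,\label{L1}\\
D\nabla_{x,r}\zeta=\nabla_{x,r}\omega+\ve F_4,\qquad D\vartheta+f\vartheta^\perp-\nabla\zeta=\ve F_5,\qquad D\varrho=\ve F_6,\label{L2}\\
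\nabla_\mu\cdot S+N^2\Delta\zeta=0,\qquad S=PD\nabla_\mu\omega+\big(f^2\zeta_r+f\varrho-h^{-1}\sigma\cdot\nabla\omega\big)e_3+\ve F_7,\label{L3}\\
\zeta=\omega=0\ \text{ at }r=0,1,\qquad m'=-fm^\perp\ \text{ for } m=\textstyle\int(v+\ve F_8).\label{L4}
\end{gather}
We put $F=(F_1,\dots,F_8)$ and
\[
\y=(v,\ \zeta,\ \omega,\ \nabla_{x,r}v,\ \nabla_{x,r}\zeta,\ \nabla_\mu\omega,\ \vartheta,\ \varrho).
\]

\begin{prop}\label{linear}
Assume \eqref{H}. Let $v,\zeta,\omega\in C^2$, $\vartheta,\varrho\in C^1$ and $F\in C^0$ satisfy \eqref{L1}--\eqref{L4}, with \eqref{L3} in the sense of distributions. Set $\Lambda(t)=\nn\y_t+\nn F_t$. Then, on $[0,t_1]$,
\begin{equation}\label{linest}
\nn\y_t^2\le C_0\|\y(0)\|^2+C\ve\Big(\Lambda(t)^2+\int_0^t\Lambda(t')^2dt'\Big).
\end{equation}
\end{prop}

\begin{proof}
We write $\B$, $\Rg$ and $\E$ for any function $G$ satisfying, respectively,
\begin{align*}
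\B:&\quad\|G(t)\|\le C\Lambda(t),\\
\Rg:&\quad\|G(t)\|\le C\Lambda(t)\quad\text{and}\quad\|DG(t)\|\le C(1+k(t))\Lambda(t),\\
\E:&\quad\|G(t)\|\le C_0k(t)\|\y(0)\|+C\ve(1+k(t))\Lambda(t).
\end{align*}
Thus $\ve\B=\E$ and $D(\ve\Rg)=\E$. For functions of time, $a\simeq a'$ means
\[
|a-a'|\le C_0k(t)\|\y(0)\|\nn\y_t+C\ve(1+k(t))\Lambda(t)^2 .
\]
We shall use that $\int DG=\frac d{dt}\int G-\ve\int G\,\nabla\cdot u$.

If $\nn g_t\le C\Lambda(t)$, then the first part of Lemma \ref{comm} gives
\begin{equation}\label{J3}
\J^3g=\Rg,\qquad \J^3Dg=\J g-\J^3g-2\sqrt{t/\pi}\,e^{-t}g^\circ=\J g+\Rg,
\end{equation}
the second for $g\in C^1$. Put $Z=\J\nabla\zeta$ and $Z_3=\J\zeta_r$. By \eqref{L2} and \eqref{JD},
\begin{equation}\label{DZ}
D(Z,Z_3)=\J\nabla_{x,r}\omega+\E,\qquad D\J\vartheta=Z-f\J\vartheta^\perp+\E,\qquad D\J\varrho=\E .
\end{equation}
In particular $\sqrt\mu Z=\Rg$. We have no uniform bound on $DZ$ itself.

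\medskip\noindent\underline{Control of the vorticity.} Let
\[
E_1=\int N_\mu^2|\J\vartheta|^2+\mu|Z|^2+Z_3^2+(\J\varrho)^2 .
\]
By \eqref{DZ} and \eqref{L1},
\[
\tfrac12E_1'\simeq\int\big(N_\mu^2\J\vartheta+\mu\J\nabla\omega\big)\cdot Z+Z_3\,\J\omega_r
\simeq\int\J v_r\cdot\J\nabla\zeta-\J\zeta_r\ \J\nabla\cdot v .
\]
By \eqref{grad}, we may move the derivatives outside $\J$ with an error $C\ve\Lambda^2$. The resulting integral vanishes, by integration by parts, because $\J\zeta=0$ on the lids. Hence
\begin{equation}\label{E1}
E_1'\simeq0 .
\end{equation}

\medskip\noindent\underline{Control of the waves.} Equation \eqref{L3} says that $A=(\sqrt\mu S_h+N^2\nabla\zeta,\ S_3)$ is divergence-free. The function $\phi=\J\omega$ vanishes on the lids. Lemma \ref{geom} therefore gives
\begin{equation}\label{orth}
\int\tilde A\cdot\nabla_{x,r}\phi=0 .
\end{equation}
We expand the two factors in terms of
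\[
\chi=\nabla_\mu\phi,\qquad \lambda=\tfrac12\sigma\cdot Z .
\]

\smallskip\noindent\emph{Expansion of $\nabla_{x,r}\phi$.} By \eqref{L2} and \eqref{J3}, $\J^3\nabla_{x,r}\omega=(Z,Z_3)+\Rg$. We apply the second form of \eqref{exp}, with $c=\Phi^T$, to the identity in \eqref{grad}. This gives
\[
\nabla_{x,r}\phi=\J\nabla_{x,r}\omega-\tfrac12L^T(Z,Z_3)+\ve\Rg .
\]
The components of $L^T(Z,Z_3)$ are $\ve\partial_1u\cdot Z$, $\ve\partial_2u\cdot Z$ and $2\lambda$. Using \eqref{DZ} and $\sqrt\mu Z=\Rg$, we find
\begin{equation}\label{phi}
\begin{gathered}
\chi=\J\nabla_\mu\omega-\lambda e_3+\ve\Rg,\\
\nabla\phi=DZ+\E,\qquad \chi_3=DZ_3+\E,\qquad \tfrac12\sigma\cdot\nabla\phi=D\lambda+\E .
\end{gathered}
\end{equation}

\smallskip\noindent\emph{Expansion of $\tilde A$.} Let $g=P\nabla_\mu\omega-h^{-1}(\sigma\cdot\nabla\zeta)e_3$. By \eqref{L2}, \eqref{coef} and \eqref{prod},
\[
S=Dg+f(f\zeta_r+\varrho)e_3+\ve F',\qquad \nn{F'}_t+\nn g_t\le C\Lambda(t).
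\]
The first form of \eqref{exp}, followed by \eqref{phi}, \eqref{P} and $\sqrt\mu Z=\Rg$, gives
\begin{equation}\label{Jg}
\J g=P\J\nabla_\mu\omega-2h^{-1}\lambda e_3+\ve\Rg=P\chi-h^{-1}\lambda e_3+\ve\Rg .
\end{equation}
Hence, by \eqref{JD},
\begin{equation}\label{JS}
\J S=PD\chi+\big(f(fZ_3+\J\varrho)-h^{-1}D\lambda\big)e_3+\E .
\end{equation}
Moreover, \eqref{J3} shows that $\J^3A=(\sqrt\mu\J g_h,\ \J g_3)+\Rg$. The second form of \eqref{exp}, with $c=h^{-1}\Phi^{-1}$, now gives
\[
\tilde A=\J A+\tfrac12(L-\tr L)\J^3A+\ve\Rg .
\]
By \eqref{Jg} and \eqref{P}, $\J g_3=h^{-1}(\chi_3-\lambda)+\ve\sqrt\mu\,\B+\ve\Rg$. So there is a function $R$ of type $\Rg$ such that
\begin{equation}\label{At}
\begin{aligned}
\tilde A_h&=\sqrt\mu(\J S_h+\ve\B)+N^2Z+\tfrac12h^{-1}(\chi_3-\lambda)\sigma+\ve R,\\
\tilde A_3&=\J S_3+\ve\B .
\end{aligned}
\end{equation}

\smallskip\noindent\emph{The cancellation.} We insert \eqref{phi}, \eqref{JS} and \eqref{At} in \eqref{orth}:
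\begin{multline*}
0\simeq\int PD\chi\cdot\chi-h^{-1}\chi_3D\lambda+f(fZ_3+\J\varrho)DZ_3\\
+\int N^2Z\cdot DZ+h^{-1}(\chi_3-\lambda)D\lambda+\ve R\cdot DZ .
\end{multline*}
The two terms containing $\chi_3D\lambda$ cancel. By \eqref{coef}, \eqref{DZ} and the bound on $DR$, each remaining term is a material derivative up to an error allowed by $\simeq$. We conclude that
\begin{equation}\label{E2}
E_2'\simeq0,\qquad E_2=\int P\chi\cdot\chi+N^2|Z|^2-h^{-1}\lambda^2+(fZ_3+\J\varrho)^2+2\ve R\cdot Z .
\end{equation}

\medskip\noindent\underline{Coercivity.} We claim that
\begin{equation}\label{coer}
\|\J\y\|^2\le C_0\big(E_1+E_2+\|\y(0)\|^2\big)+C\ve\Lambda^2 .
\end{equation}
For the components $\nabla_\mu\omega$, $\nabla_{x,r}\zeta$, $\vartheta$ and $\varrho$, this follows from the definitions and \eqref{phi}. Then \eqref{L1} gives the same bound for $\J v_r$, $\J\nabla\cdot v$ and $\J\curl v$.

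For $\J\nabla v$, we apply $\|\nabla V\|^2=\|\nabla\cdot V\|^2+\|\curl V\|^2$ to $V=\J v$ and use \eqref{grad}. Poincar\'e's inequality gives $\|\J\omega\|\le\|\chi_3\|$ and $\|\J\zeta\|\le\|Z_3\|+C\ve\Lambda$.

It remains to bound the mean of $\J v$. By \eqref{exp}, $h\J(h^{-1}(v+\ve F_8))=\J v+\ve\B$. Since $|m|$ is constant, Lemma \ref{geom} gives
\[
\Big|\int\J v\Big|\le|m(0)|+C\ve\Lambda\le C_0\|\y(0)\|+C\ve\Lambda .
\]
The Poincar\'e--Wirtinger inequality completes the proof of \eqref{coer}.

Finally, $E_1(0)=E_2(0)=0$. We integrate \eqref{E1} and \eqref{E2}, using that $\Lambda$ is nondecreasing and $\int_0^\infty k=1$. With \eqref{coer}, this yields
\[
\nn\y_t^2\le C_0\|\y(0)\|\nn\y_t+C\ve\Big(\Lambda(t)^2+\int_0^t\Lambda^2\Big),
\]
and \eqref{linest} follows from Young's inequality.
\end{proof}

\subsection{Estimates for system \eqref{PE}}

\begin{prop}\label{nonlinear}
Consider a solution of class $C^{12}$ with admissible data. Assume \eqref{H} and $\sup_{[0,t_1]}|\Y|_6\le K$. Then, on $[0,t_1]$,
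\begin{equation}\label{apriori}
|\Y|_6+\|\Y\|_9+\|\partial_r\Y\|_6\le C_0e^{C\ve t}\big(\|\Y(0)\|_{10}+\|\partial_r\Y(0)\|_6\big).
\end{equation}
\end{prop}

\begin{proof}
\underline{Control of the tangential derivatives.} Let $|\alpha|\le10$, and apply $\partial^\alpha$ to the identities of Lemma \ref{identities}. Then $\y=\partial^\alpha\Y$ solves \eqref{L1}--\eqref{L4}. The sources $\ve F$ come from
\[
\ve\partial^\alpha\Q,\qquad \ve[\partial^\alpha,u]\cdot\nabla\Y,\qquad [\partial^\alpha,P]D\nabla_\mu w,\qquad [\partial^\alpha,h^{-1}\sigma]\cdot\nabla w,
\]
possibly multiplied by $P$. Recall that $w$ is a component of $\Y$, and that $D$ involves only tangential derivatives. Thus $F$ is a sum of terms
\[
c(r,\Y)\,\partial^{\beta_1}\Y\cdots\partial^{\beta_l}\Y,\qquad l\ge1,\quad \max|\beta_i|\le10,\quad \textstyle\sum|\beta_i|\le11,
\]
with $c$ smooth. All factors but the highest have order at most $5$. Their product and its material derivative are therefore bounded by $C$.

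Put $E(t)=\sum_{|\alpha|\le10}\nn{\partial^\alpha\Y}_t$. By \eqref{prod}, $\nn F_t\le CE(t)$, and Proposition \ref{linear} gives
\[
E(t)^2\le C_0\|\Y(0)\|_{10}^2+C\ve\Big(E(t)^2+\int_0^tE^2\Big).
\]
For small $\ve$, Gr\"onwall's lemma and \eqref{remove} imply
\begin{equation}\label{tang}
\|\Y(t)\|_9\le C_0E(t)\le C_0e^{C\ve t}\|\Y(0)\|_{10}.
\end{equation}

\medskip\noindent\underline{Control of the vertical derivative.} The operator $\J$ is not needed here. Let $|\alpha|\le6$, $\vartheta=\partial^\alpha\theta$ and $\zeta=\partial^\alpha\eta$. By \eqref{N1},
\[
\Delta_\mu w=-N_\mu^2\nabla\cdot\theta+\ve\nabla_{x,r}\cdot\Q .
\]
Differentiating \eqref{N2}, we therefore find
\[
D\nabla_\mu\vartheta+f\nabla_\mu(\vartheta^\perp)-\nabla_\mu\nabla\zeta=\ve G_1,\qquad
D\Delta_\mu\zeta+N_\mu^2\nabla\cdot\vartheta=\ve G_2 .
\]
Each term of $G_1$ and $G_2$ has one factor of the form $\partial^\beta\Y$ with $|\beta|\le7$, or $\partial^\beta\partial_r\Y$ with $|\beta|\le6$. Its other factors are controlled by $|\Y|_6$. Hence
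\[
\|G_1\|+\|G_2\|\le C\big(\|\Y\|_7+\|\partial_r\Y\|_6\big).
\]

Set
\[
E_3=\sum_{|\alpha|\le6}\int|\nabla_\mu\vartheta|^2+N_\mu^{-2}(\Delta_\mu\zeta)^2 .
\]
Since $\vartheta=0$ on the lids,
\[
\sum_{i=1,2}\int\nabla_\mu\vartheta_i\cdot\nabla_\mu\partial_i\zeta=\int(\nabla\cdot\vartheta)\Delta_\mu\zeta .
\]
This is the only place where the second condition in \eqref{lids} is used. The terms without a factor $\ve$ cancel, and
\[
E_3'\le C\ve\big(\|\Y\|_7+\|\partial_r\Y\|_6\big)^2 .
\]

The components of $\partial_r\Y$ other than $\theta_r$, $\eta_{rr}$, $u_{rr}$, $w_{rr}$ and $q_r$ are controlled by $\Y$ and $\nabla\Y$. The energy $E_3$ controls $\theta_r$, and also $\eta_{rr}=\Delta_\mu\eta-\mu\Delta\eta$ up to $\nabla\Y$. The last three are obtained by differentiating \eqref{N1} in $r$. Therefore
\[
\|\partial_r\Y\|_6\le C_0\big(\sqrt{E_3}+\|\Y\|_7\big)+C\ve\big(\|\partial_r\Y\|_6+\|\Y\|_6\big).
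\]
For small $\ve$, Gr\"onwall's lemma and \eqref{tang} give the bound on $\|\partial_r\Y\|_6$. The bound on $|\Y|_6$ follows from \eqref{sob}.
\end{proof}

\section{Estimates for the difference of two solutions}\label{S4}

\begin{prop}\label{diff}
Consider two solutions with the same $\ve$ and $\mu\in[0,\mu_0]$, both satisfying \eqref{H}. Then, on $[0,t_1]$,
\begin{equation}\label{diffest}
\|(\Y-\Y')(t)\|\le C\|(\Y-\Y')(0)\|_1,\qquad \|\partial_t\Y(t)\|\le C\|\partial_t\Y(0)\|_1 .
\end{equation}
\end{prop}

\begin{proof}
We use the operators $D$ and $\J$ of the first solution, and subtract the identities of Lemma \ref{identities}. For a component $g$ of $\Y$,
\[
Dg-D'g'=D(g-g')+\ve(u-u')\cdot\nabla g' .
\]
The other source terms are $\ve(\Q-\Q')$, $(P-P')D'\nabla_\mu w'$ and $(h^{-1}\sigma-h'^{-1}\sigma')\cdot\nabla w'$.

It follows that, for $|\alpha|\le1$, the vector $\y=\partial^\alpha(\Y-\Y')$ solves \eqref{L1}--\eqref{L4}. The source $F$ is a sum of terms $c\,\partial^\beta(\Y-\Y')$ with $|\beta|\le1$. The coefficients $c$ involve at most two tangential derivatives of $\Y$ and $\Y'$, so $|c|+|Dc|\le C$. The argument that led to \eqref{tang} now gives the first estimate.

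For the second, we take $\Y'(t)=\Y(t+s)$, divide by $s$, and let $s\to0^+$.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S5}

\noindent\underline{Step 1:} \emph{The time of existence is independent of $\mu>0$.} Let $C_0$ be the constant in \eqref{apriori}, and set $K=\max(1,6C_0M_1)$. Let $C_1$ be the value of $C$ in \eqref{apriori} for this $K$ and for $T=1$. We choose $T=\min(1,1/C_1)$, and then $\ve_0$ small.

Take the solution of Proposition \ref{local}. At $t=0$ the isopycnal coordinates are defined, and $|\Y|_6\le K/2$ by \eqref{I1} and \eqref{sob}. Let $t_1\le\min(t^*,T/\ve)$ be the supremum of the times up to which the coordinates are defined and $|\Y|_6\le K$.

By \eqref{apriori}, $|\Y|_6\le K/2$ on $[0,t_1)$. Thus the Lipschitz norm of $(u,w,b)$ is bounded, and $t_1<t^*$. Also $\partial_z(B+\ve b)=N^2/h$ is bounded below. By continuity, $t_1=T/\ve$. The bound \eqref{bound} follows from \eqref{apriori}, \eqref{beta} and the chain rule.

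\medskip\noindent\underline{Step 2:} \emph{Existence for $\mu=0$.} Fix $\ve$ and the data, and let $\mu\to0$. By \eqref{apriori}, the functions $\partial^\alpha\Y$ with $|\alpha|\le5$ are uniformly Lipschitz in $(t,x)$. They are also uniformly $\frac12$-H\"older in $r$ with values in $L^2(\mathbb T^2)$. Hence they are equicontinuous, and a subsequence converges uniformly.

In particular $(u,w,b)$ converges in $C^1$ in the original variables. The limit solves \eqref{PE} with $\mu=0$. It satisfies \eqref{bound} and $|\Y|_5\le K/2$.

\medskip\noindent\underline{Step 3:} \emph{Regularity of the limit.} Eliminating $\Pi$ in \eqref{iso} and passing to the limit, we get
\begin{equation}\label{hyd}
Du_r=N^2\nabla\eta-fu_r^\perp-\ve u_r\cdot\nabla u,\qquad D\eta_r=-(1+\ve\eta_r)\nabla\cdot u .
\end{equation}
Write $g\in C^l_j$ if $\partial^\alpha\partial_r^ig$ is continuous for $i\le j$ and $|\alpha|+i\le l$. By Step 2, $(u,\eta)\in C^5_1$.

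Suppose that $(u,\eta)\in C^5_j$. Then \eqref{hyd} is a linear transport system for $(u_r,\eta_r)$ in which $r$ is only a parameter. Its coefficients, source and data are in $C^4_j$. Solving along characteristics gives $(u_r,\eta_r)\in C^4_j$, that is, $(u,\eta)\in C^5_{j+1}$. By induction $(u,\eta)\in C^5$, and hence $(u,b)\in C^5$ in the original variables.

\medskip\noindent\underline{Step 4:} \emph{Uniqueness and dependence on the data.} Suppose that another solution has the same data and agrees with ours on $[0,t_0]$, with $0\le t_0<T/\ve$. The tangential derivatives of $\Y$ and $\Y'$ of order at most $3$ then agree at $t_0$. For $t_0=0$ this follows from Lemma \ref{initial}.

Hence the second solution satisfies \eqref{H} slightly beyond $t_0$. By Proposition \ref{diff}, the two solutions agree there too. This proves uniqueness.

Finally, \eqref{lip} follows from \eqref{diffest} and \eqref{I2}. Indeed, the solutions are uniformly Lipschitz, and the two changes of coordinates differ by $\ve(\eta-\eta')$. \qed

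\section{Proof of Theorems \ref{T2} and \ref{T3}}\label{S6}

Let $f\ne0$. In this section $C$ may also depend on $M$, and $O(\ve)$ refers to the $L^2$ norm. The functions $\bar q$ and $\psi$ are evaluated at $(\ve t,x,r)$. We set
\[
\mathcal G\varphi=(\nabla^\perp\varphi,\ -fN^{-2}\varphi_r).
\]
As in \cite{EM}, the slow dynamics is found from the potential vorticity. The oscillations are removed by a corrector, in the manner of Schochet \cite{Sc}.

\begin{lemma}\label{QGlemma}
Consider a solution with admissible data of size $M$ that satisfies \eqref{H}. Then, on $[0,t_1]$,
\[
q-\bar q=O(\ve),\qquad (u,\eta)-\mathcal G\psi=\partial_t\Xi+O(\ve),
\]
where $\|\Xi\|\le C$ and $\|\partial_t\Xi\|\le C\|\partial_t\Y\|$.
\end{lemma}

\begin{proof}
Let $\mathbb P$ be the orthogonal projection onto the closed subspace $\mathcal GH^1(\Omega)$, for the quadratic form $\int|u|^2+N^2\eta^2$. It commutes with $\partial_t$ and $\nabla$. The first two equations of \eqref{iso} give
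\[
(u,\eta)=\mathcal G(\Pi/f)+\partial_t\big(u^\perp/f,\,-\mu N^{-2}w\big)+O(\ve).
\]
Hence
\[
(1-\mathbb P)(u,\eta)=\partial_t\Xi+O(\ve),\qquad \Xi=(1-\mathbb P)\big(u^\perp/f,\,-\mu N^{-2}w\big).
\]
This function satisfies the stated bounds, and $\|\nabla\Xi\|\le C$.

Since $\eta=\psi_r=0$ on the lids, the scalar product of $(u,\eta)-\mathcal G\psi$ with $\mathcal G\varphi$ equals
\[
-\int(\curl u-f\eta_r-\bar q)\,\varphi .
\]
We take $\varphi$ of mean zero, and use \eqref{N1} and the Poincar\'e--Wirtinger inequality. This bounds $\mathbb P(u,\eta)-\mathcal G\psi$, and gives
\begin{equation}\label{dec}
\|(u,\eta)-\mathcal G\psi-\partial_t\Xi\|\le C\big(\|q-\bar q\|+\ve\big).
\end{equation}

Next, $Dq=0$ and \eqref{QG} imply $D(q-\bar q)=-\ve(u-\nabla^\perp\psi)\cdot\nabla\bar q$. Put
\[
d=q-\bar q+\ve\,\Xi_h\cdot\nabla\bar q .
\]
By Proposition \ref{QGglobal}, $D(\Xi_h\cdot\nabla\bar q)=\partial_t\Xi_h\cdot\nabla\bar q+O(\ve)$. So \eqref{dec} gives
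\[
\|Dd\|\le C\ve(\|d\|+\ve).
\]
By \eqref{beta} and \eqref{N1}, $d(0)=O(\ve)$. Gr\"onwall's lemma yields $d=O(\ve)$ on $[0,t_1]$, and the lemma follows from \eqref{dec}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By \eqref{beta} and \eqref{N1}, the quantity $\curl u+f\partial_z(N^{-2}b)$, computed in the original variables, differs from $q$ by at most $C\ve$ at each point. Since $|z-r|\le C\ve$ and $\bar q$ is Lipschitz, the first estimate follows from Lemma \ref{QGlemma}.

Similarly, as functions on $\Omega$, the pair $(u,b)$ in the original variables and the pair $(u,-N^2\eta)$ in isopycnal variables differ by $O(\ve)$. Integrating the second identity of Lemma \ref{QGlemma} in time gives the second estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
We first take $\mu>0$. Let $\Y_g$ be the vector $\Y$ formed from $(u,\eta)=\mathcal G\psi$ and $w=0$, with $\theta$ and $q$ defined by \eqref{N1} without the terms $\ve\Q$. By Proposition \ref{QGglobal} and equation \eqref{QG},
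\[
|\Y_g|_6+\|\Y_g\|_9+\|\partial_r\Y_g\|_6\le K_g\qquad\text{on }[0,T/\ve],
\]
where $K_g$ depends on $M$ and $T$ but not on $\ve$ or $\mu$.

Fix $K\ge2K_g+2$, at least as large as the constant $K$ of Section \ref{S5}. Define $t_1$ as in Step 1, with the present $K$ and $T$. As there, $t_1<t^*$. Step 1 also shows that $t_1\ge1$ for small $\ve$.

On $[0,t_1]$, estimates \eqref{diffest} and \eqref{I3} give $\|\partial_t\Y\|\le C(\ve+\delta)$. By Lemma \ref{QGlemma} and $w=D\eta$,
\begin{equation}\label{close}
\|(u,\eta)-\mathcal G\psi\|+\|w\|\le C(\ve+\delta).
\end{equation}
Let $G=\Y-\Y_g$. By \eqref{apriori},
\[
\|G\|_9+\|\partial_rG\|_6\le C,
\]
and $(u,\eta,w)$ is bounded in $H^2$. Interpolating this $H^2$ bound with \eqref{close}, and using \eqref{N1}, we get $\|G\|\le C(\ve+\delta)^{1/2}$.

Since $t_1\ge1$, the Landau--Kolmogorov inequality in time gives $\|\partial_t^jG\|\le C(\ve+\delta)^{1/6}$ for $j\le6$. We interpolate in $x$ with the bound on $\|G\|_9$, and then apply \eqref{sob}. The result is
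\[
|G|_6\le C(\ve+\delta)^a\qquad\text{for an absolute constant }a>0 .
\]

For small $\ve_1$, we conclude that $|\Y|_6\le K_g+1\le K/2$ on $[0,t_1]$. Hence $t_1=T/\ve$, and \eqref{close} is the desired estimate after a return to the original variables. The case $\mu=0$ and uniqueness follow from Steps 2--4 of Section \ref{S5}.
\end{proof}

\section{Final comments}
We have not treated data that violate \eqref{lids}. By Remark \ref{necessary}, such data would require a weaker norm than the one in \eqref{bound}. We have also kept the Boussinesq approximation and have considered perturbations of a state of rest. Thus the non-Boussinesq effects and background shear flows allowed in the short time theory of \cite{Fr} are not covered.

\appendix
\section{}

\subsection{Proof of Lemma \ref{comm}}\label{A1}
We argue along a fixed trajectory, where $D=\frac d{dt}$ and $\J$ is the convolution with $k$. The first part of the lemma follows from $k*k=e^{-t}$ and from differentiating the convolution.

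For the second part, let $Ig(t)=\int_0^t(\pi(t-t'))^{-1/2}g(t')\,dt'$, so that $\J g=e^{-t}I(e^tg)$. If $g\in C^1$, then $G=Ig$ is absolutely continuous, $G(0)=0$ and $g=IG'$. By Fubini's theorem,
\[
I(cg)(t)=\int_0^t\bar c(t,t')G'(t')\,dt',\qquad
\bar c(t,t')=\frac1\pi\int_0^1\frac{c(t'+s(t-t'))}{\sqrt{s(1-s)}}\,ds .
\]
Note that $\bar c(t,t)=c(t)$. We integrate by parts and replace $g$ by $e^tg$. This gives the first form of \eqref{exp}, with
\begin{gather*}
R_1(t)=-\int_0^te^{-(t-t')}\kappa(t,t')\,\J g(t')\,dt',\\
\kappa(t,t')=\frac1\pi\int_0^1c'(t'+s(t-t'))\sqrt{\frac{1-s}s}\,ds .
\end{gather*}
The identity extends to continuous $g$ by density.

We have $\kappa(t,t)=\frac12c'(t)$, and the derivatives of $\kappa$ of order $j$ are bounded by $\frac12c_{j+1}$. Since $e^t\J g=(e^t\J^3g)'$, a second integration by parts gives the second form of \eqref{exp}, with
\[
R_2(t)=\int_0^te^{-(t-t')}\partial_{t'}\kappa(t,t')\,\J^3g(t')\,dt' .
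\]
The estimates follow from these formulas and their derivatives in $t$. We use Minkowski's inequality, and the fact that transport changes $L^2$ norms by a factor at most $2$. \qed

\subsection{Proof of Lemma \ref{initial}}\label{A2}
We work in the original variables. Consider the problem
\[
v+\nabla\pi=g_1,\qquad \mu\omega+\partial_z\pi=\sqrt\mu g_2+g_3,\qquad \nabla\cdot v+\partial_z\omega=0,\qquad \omega|_{z=0,1}=0 .
\]
It is uniquely solvable for $(v,\omega)$ by a Helmholtz decomposition. For $\mu=0$, this is the decomposition on $\mathbb T^2$ applied to the vertical mean. We claim that
\begin{equation}\label{leray}
\|(v,\sqrt\mu\omega)\|_{H^j}\le C_0\big(\|(g_1,g_2)\|_{H^j}+\|g_3\|_{H^{j+1}}\big),\qquad j\le13 .
\end{equation}
Subtracting $\int_0^zg_3$ from $\pi$, we may assume that $g_3=0$. Testing with $(v,\omega)$ gives the $L^2$ bound, and likewise the bound for all horizontal derivatives. The vertical derivatives follow by induction from
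\[
\partial_z\omega=-\nabla\cdot v,\qquad \partial_zv=\mu\nabla\omega+\partial_zg_1-\sqrt\mu\nabla g_2 .
\]

Let $\mathbf U=(u,\sqrt\mu w,b)$. By \eqref{leray} and $\|w\|_{H^j}\le C_0\|u\|_{H^{j+1}}$, system \eqref{PE} has the form
\[
\partial_t\mathbf U=\mathcal A\mathbf U+\ve\mathcal N(\mathbf U,\mathbf U).
\]
Here $\mathcal A$ is linear and $\mathcal N$ is bilinear. Both map $H^{j+1}$ to $H^j$ uniformly in $\mu$, for $j\ge0$ and $j\ge2$ respectively.

This determines $\partial_t^j\mathbf U(0)\in H^{14-j}$ for $j\le12$, as a bounded and Lipschitz function of data of size $M$. So at $t=0$ the space-time derivatives of $\mathbf U$ up to order $12$, and those of $w$ up to order $11$, are bounded. Moreover,
\[
\eta=-b\int_0^1(B^{-1})'(B(z)+s\ve b)\,ds
\]
is a smooth function of $(z,b,\ve)$. The chain rule gives \eqref{I1} and \eqref{I2}.

Finally, $\mathcal A$ annihilates $\mathbf U_g=(\nabla^\perp\psi,0,f\partial_z\psi)(0)$. Hence
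\[
\partial_t^j\mathbf U(0)=\mathcal A^j(\mathbf U(0)-\mathbf U_g)+O(\ve)\quad\text{in }H^{3-j},\qquad j=1,2,3,
\]
and $\|\mathbf U(0)-\mathbf U_g\|_{H^3}\le C_0\delta$. Derivatives at fixed $r$ and at fixed $z$ differ by terms of order $\ve$, so \eqref{I3} follows. \qed

\end{document}
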